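\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=3cm]{geometry}
\usepackage{titlesec}
\usepackage[hidelinks]{hyperref}
\titleformat{\subsection}{\normalfont\itshape}{\thesubsection.\enspace}{1pt}{}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\dv}{\operatorname{div}}
\allowdisplaybreaks

\begin{document}
\title{One-sided $L^2$ pressure criteria for the stationary\\ Navier--Stokes equations in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\hrule

\begin{abstract}
We prove that a weak solution of the stationary Navier--Stokes equations on $\T^n$, $n\ge5$, is regular as soon as the negative part of the pressure, or the positive part of the head pressure, belongs to $L^2$. The exponent does not depend on $n$ and lies below the scale-invariant value $n/2$. Neither smallness nor an energy inequality is assumed. In particular, every solution in $L^4$ is regular. In dimension five we also show that a single bounded velocity component is enough. The proof pairs a one-sided bound on the heat averages of the pressure with the Hardy-space structure of its Laplacian.
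\end{abstract}

\tableofcontents

\section{Introduction}

We study the stationary Navier--Stokes equations on the torus $\T^n=\R^n/\mathbb Z^n$, $n\ge5$:
\begin{equation}\label{eq:ns}
-\Delta u+(u\cdot\nabla)u+\nabla P=f,\qquad \dv u=0.
\end{equation}
Here $u$ is the velocity, $P$ is the pressure, and the force $f$ lies in $L^q$ for a fixed $q\in(n/2,\infty)$. A \emph{weak solution} is a distributional solution with
\begin{equation}\label{eq:class}
u\in H^1,\qquad P\in L^1,\qquad \int u=0,\qquad \int P=0.
\end{equation}
It is \emph{regular} if $u\in W^{2,q}$ and $P\in W^{1,q}$. A regular velocity is bounded, and it is smooth when $f$ is. We write $g_\pm=\max\{\pm g,0\}$ and denote the head pressure by
\[
Q=P+\tfrac12|u|^2.
\]
Our main result says that a weak solution can be singular only if both $P_-$ and $Q_+$ fail to be square integrable.

The role of $Q$ is seen from a formal computation. Put $\omega_{ij}=\partial_ju_i-\partial_iu_j$ and $|\omega|^2=\frac12\sum\omega_{ij}^2$. For a smooth solution with $\dv f=0$,
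\begin{equation}\label{eq:formal}
-\Delta Q+u\cdot\nabla Q=-|\omega|^2+f\cdot u.
\end{equation}
Multiplication by a power of $Q_+$ removes the drift and gives an upper estimate for $Q$. For a weak solution, however, $Q$ is only known to lie in $L^{n/(n-2)}$. Neither \eqref{eq:formal} nor this multiplication is then justified.

Weak solutions are regular for $n\le4$; see Gerhardt~\cite{Gerhardt}. For $n\ge5$ their regularity is a long-standing open problem, and the case $n=5$ is commonly viewed as a model for the evolution problem in three dimensions; see \cite{Struwe88,BGLWX1,BGLWX2}. Two lines of work have developed around it.

The first constructs \emph{some} regular solution. It was begun by Frehse and R\r{u}\v{z}i\v{c}ka~\cite{FR94,FR94b} and Struwe~\cite{Struwe95}, and rests on the principle that a bound for $Q_+$ in $L^m$, with $m>n/2$, leads to regularity. Dimensions $n\le15$ were reached on the torus in \cite{FR95} and on $\R^n$ by Li and Yang~\cite{LiYang}. Wang and Yang~\cite{WangYang} recently removed the restriction on $n$ in both settings. For homogeneous forces see \cite{BGLWX2,GLWX,Ma}.

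The second line asks when a \emph{given} weak solution is regular. The classical condition is $u\in L^n$~\cite{Galdi}, and smallness in $L^{n,\infty}$ also suffices~\cite{KimKozono}. Bang, Gui, Liu, Wang and Xie~\cite{BGLWX1} removed isolated singularities with $|u|\le C/|x|$ for arbitrary $C$. For the Dirichlet problem, Frehse and R\r{u}\v{z}i\v{c}ka~\cite{FR98} went below scaling: it is enough that $u\in L^s$ with $s\ge4$ and $s>n/2$. All the Lebesgue exponents in these criteria grow with the dimension.

This leaves the question whether regularity follows from a condition on $u$ or $P$ whose exponent is independent of $n$, such as the condition $u\in L^4$ under which the energy identity holds. We answer it affirmatively on the torus, and show that only one sign of the pressure matters. The two alternatives in our theorem are modelled on those of Seregin and \v{S}ver\'ak~\cite{SereginSverak}, who proved regularity for the three-dimensional evolution problem when $P$ is bounded below or $Q$ is bounded above. We do not prove that every weak solution is regular; see Remark~\ref{rem:endpoint}.

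\subsection{Main results}

Norms and integrals are over $\T^n$ when no domain is shown.

\begin{theorem}\label{thm:main}
Let $n\ge5$, $n/2<q<\infty$ and $f\in L^q$. For a weak solution $(u,P)$ of \eqref{eq:ns}, the following are equivalent:
\begin{enumerate}
\item[(i)] $P_-\in L^2$;
\item[(ii)] $\bigl(P+\frac12|u|^2\bigr)_+\in L^2$;
\item[(iii)] $(u,P)$ is regular.
\end{enumerate}
When they hold, $\|u\|_{W^{2,q}}+\|P\|_{W^{1,q}}\le C(n,q,\|f\|_q)$.
\end{theorem}

If a distributional solution has $u\in L^4$, the linear theory gives $u\in H^1$ and $P\in L^2$. Thus $u\in L^4$ implies regularity in every dimension. Condition (ii) lowers the exponent for the head pressure from $m>n/2$ to $m=2$.

In dimension five, condition (i) can be recovered from one component. Write $x=(x_h,z)\in\T^4\times\T$ and $u=(u_h,u_5)$.

\begin{theorem}\label{thm:one}
Let $n=5$, $5/2<q<\infty$ and $f\in L^q$. A weak solution of \eqref{eq:ns} is regular if
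\begin{equation}\label{eq:one}
\int_\T\|u_5(\cdot,z)\|_{L^\infty(\T^4)}^2\,dz<\infty,
\end{equation}
and in particular if $u_5$ is bounded.
\end{theorem}

This is a stationary counterpart of the one-component theorem of Neustupa and Penel~\cite{NP}. In dimension five both theorems have an interior version.

\begin{corollary}\label{cor:local}
Let $\mathcal O\subset\R^5$ be open and $f\in L^\infty(\mathcal O)$. Let $(u,P)\in H^1(\mathcal O)\times L^{5/3}(\mathcal O)$ solve \eqref{eq:ns} in $\mathcal O$ and satisfy
\begin{equation}\label{eq:lei}
\int_{\mathcal O}|\nabla u|^2\chi\le\int_{\mathcal O}\bigl(\tfrac12|u|^2\Delta\chi+Qu\cdot\nabla\chi+\chi f\cdot u\bigr),\qquad 0\le\chi\in C_c^\infty(\mathcal O).
\end{equation}
If $P_-\in L^2_{\rm loc}$, or $Q_+\in L^2_{\rm loc}$, or $u_5\in L^\infty_{\rm loc}$, then $u\in W^{2,s}_{\rm loc}(\mathcal O)$ for every $s<\infty$.
\end{corollary}

\subsection{Strategy of the proof}

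The method comes from the work of Liu and Luo~\cite{LiuLuo} on the Liouville problem for stationary magnetohydrodynamics in $\R^3$. They bound the heat averages of the pressure by means of the momentum equation in one fixed direction. They then balance this bound against $\Delta P\in\mathcal H^1$, in the manner of Hedberg~\cite{Hedberg}, and reach $P\in L^2$ after a finite iteration. A truncation of the velocity finally gives the energy identity. (For the link between $P\in L^2$ and the energy identity in the evolution problem, see Kukavica~\cite{Kukavica}.)

We move this scheme from large to small scales. For Theorem~\ref{thm:main}, the fixed direction is replaced by the radial one, in which the error has a sign. The resulting identity is a Gaussian form of the weighted identities in \cite{FR94,Struwe95}.

Let $\mathbb P$ be the Leray projection. Replacing $f$ by $\mathbb Pf$ changes $P$ by a function in $W^{1,q}\subset L^2$, which affects none of the statements above. On the torus we therefore assume from now on that $\dv f=0$. Periodic functions are regarded as functions on $\R^n$, and $e^{t\Delta}g=K_t*g$ with $K_t(y)=(4\pi t)^{-n/2}e^{-|y|^2/4t}$.

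\begin{lemma}\label{lem:structure}
For a weak solution, $\Theta(x,t)=-t\,e^{t\Delta}P(x)$ satisfies
\begin{equation}\label{eq:structure}
\partial_t\Theta(x,t)=-e^{t\Delta}Q(x)+\frac1{4t}\int_{\R^n}\bigl(y\cdot u(x-y)\bigr)^2K_t(y)\,dy.
\end{equation}
\end{lemma}

\begin{proof}
The divergence of \eqref{eq:ns} gives $-\Delta P=\partial_i\partial_j(u_iu_j)$. Since $\partial_i\partial_jK_t=\bigl(\frac{y_iy_j}{4t^2}-\frac{\delta_{ij}}{2t}\bigr)K_t$, we get
\[
-t\,\partial_te^{t\Delta}P=\frac1{4t}\int_{\R^n}\bigl(y\cdot u(x-y)\bigr)^2K_t(y)\,dy-\frac12e^{t\Delta}|u|^2 .
\]
Now subtract $e^{t\Delta}P$ from both sides.
\end{proof}

The lemma bounds $t\,e^{t\Delta}P$ by a potential $W$ of $Q_+$. We keep this bound pointwise, so that the splitting of \cite{LiuLuo} gives
\[
P^2\le CW(A+W),\qquad A\in L^1,
\]
for \emph{every} weak solution. The pressure is therefore square integrable on each sublevel set of $W$. Under (ii), cutting off along these sets justifies the formal test of \eqref{eq:formal}. Under (i), we justify it by truncating in $Q$ and $|u|$ simultaneously. Both arguments are in Section~\ref{sec:criteria}.

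Section~\ref{sec:structure} shows that, once this test is available, a finite iteration carries $Q_+$ from the energy class past the exponent $n/2$. Each step is sublinear in $W$. A sublinear bound for the Newtonian potential of $Q_+$ is also the key to the existence theorem of \cite{WangYang}. The difference here is that $W$ is not known to be bounded at the outset. Theorem~\ref{thm:one} uses the directional identity of \cite{LiuLuo} itself.

\section{Preliminaries}

Fix a weak solution and a number $M\ge\|f\|_q+\|\nabla u\|_2$. Unless stated otherwise, $C$ depends only on $n$, $q$, $M$ and the exponents in use. Sobolev's inequality and the Calder\'on--Zygmund estimate for $-\Delta P=\partial_i\partial_j(u_iu_j)$ give
\begin{equation}\label{eq:energyclass}
\|u\|_{2^*}+\|P\|_{n/(n-2)}+\|Q\|_{n/(n-2)}\le C,\qquad 2^*=\frac{2n}{n-2}.
\end{equation}
We also have $|\nabla u|^2-|\omega|^2=\partial_iu_j\partial_ju_i=\partial_i\partial_j(u_iu_j)$.

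\subsection{Heat kernels and a commutator}

We use the elementary inequalities
\begin{equation}\label{eq:kernel}
\begin{gathered}
K_t\le2^{n/2}K_s\quad(t\le s\le2t),\qquad |\nabla K_t|\le Ct^{-1/2}K_{2t},\\
\fint_{B_{2r}(x)}|g|\le Ce^{s\Delta}|g|(x)\quad(r^2\le s\le4r^2).
\end{gathered}
\end{equation}
For periodic $g$ and $1\le m\le\infty$ one has $\|e^{t\Delta}g\|_\infty\le C(1+t^{-n/2m})\|g\|_m$. The maximal operator $\M g=\sup_{t>0}e^{t\Delta}|g|$ is bounded on $L^m$ for $m>1$. We fix a smooth function $\theta:[0,\infty)\to[0,1]$ with $\theta=1$ on $[0,1]$ and $\theta=0$ on $[2,\infty)$.

For $0<\tau\le1$, and suppressing $\tau$ in the notation, put
\[
v=e^{\tau\Delta}u,\quad \Omega=e^{\tau\Delta}\omega,\quad H=e^{\tau\Delta}Q,\quad F=e^{\tau\Delta}f,\quad \sigma=e^{\tau\Delta}(\omega u)-\Omega v .
\]

\begin{lemma}\label{lem:comm}
These smooth functions satisfy
\begin{gather}
-\Delta v+\Omega v+\sigma+\nabla H=F,\label{eq:lamb}\\
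-\Delta H+v\cdot\nabla H=-|\Omega|^2+F\cdot v+\dv\sigma-v\cdot\sigma.\label{eq:H}
\end{gather}
As $\tau\to0$, both $\sigma$ and $\dv\sigma$ tend to $0$ in $L^1$. If $E_\tau$ are measurable sets and $e^{\tau\Delta}|u|^2\le g$ on $E_\tau$ for a fixed $g\in L^2$, then
\begin{equation}\label{eq:flux}
\lim_{\tau\to0}\int_{E_\tau}|v\cdot\sigma|=0.
\end{equation}
\end{lemma}

\begin{proof}
Equation \eqref{eq:lamb} follows from $(u\cdot\nabla)u=\omega u+\frac12\nabla|u|^2$. We have $v\cdot\Omega v=0$ and $\dv(\Omega v)=-v\cdot\Delta v-|\Omega|^2$. Subtracting the divergence of \eqref{eq:lamb} from its scalar product with $v$ gives \eqref{eq:H}.

Both terms of $\sigma$ tend to $\omega u$ in $L^1$. For $\dv\sigma$ we use the commutator argument of DiPerna and Lions~\cite{DL}. For a matrix field $a\in L^2$ and a vector field $b\in H^1$, the divergence of $e^{\tau\Delta}(ab)-(e^{\tau\Delta}a)(e^{\tau\Delta}b)$ equals
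\[
\int_{\R^n}\partial_iK_\tau(y)\,a_{ij}(x-y)\bigl(b_j(x-y)-e^{\tau\Delta}b_j(x)\bigr)\,dy-(e^{\tau\Delta}a_{ij})\,\partial_ie^{\tau\Delta}b_j .
\]
Since $\|b(\cdot-y)-e^{\tau\Delta}b\|_2\le C(|y|+\sqrt\tau)\|\nabla b\|_2$, its $L^1$ norm is at most $C\|a\|_2\|\nabla b\|_2$. It tends to zero for smooth $a,b$, hence for all $a,b$ by density.

Finally, Cauchy--Schwarz gives $|v\cdot\sigma|\le C\,(e^{\tau\Delta}|u|^2)\,(e^{\tau\Delta}|\nabla u|^2)^{1/2}$. The last factor converges in $L^2$, so $\mathbf 1_{E_\tau}|v\cdot\sigma|$ is uniformly integrable as $\tau\to0$. It also tends to zero in measure, and \eqref{eq:flux} follows from Vitali's theorem.
\end{proof}

\subsection{The Hardy estimate for the pressure}

We quote two facts. For $w\in H^1(\R^n;\R^n)$, every $2\times2$ minor of $\nabla w$ lies in the Hardy space $\mathcal H^1(\R^n)$, with norm at most $C\|\nabla w\|_{L^2(\R^n)}^2$~\cite{CLMS}. For $S\in\mathcal H^1(\R^n)$, the function $\sup_{t>0}|e^{t\Delta}S|$ has integral at most $C\|S\|_{\mathcal H^1}$~\cite{Stein}. For $0<r\le1$ define
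\[
\D(r)=\sup_x\,r^4\fint_{B_r(x)}|\nabla u|^2,\qquad A_r=\sup_{0<t\le r^2}|e^{t\Delta}\Delta P|,\qquad A=A_1.
\]
Each $\D(r)$ is finite. Integrating $\partial_te^{t\Delta}P=e^{t\Delta}\Delta P$, we find that almost everywhere
\begin{equation}\label{eq:split}
|e^{\tau\Delta}P-e^{t\Delta}P|\le tA_r,\qquad 0\le\tau\le t\le r^2.
\end{equation}

\begin{lemma}\label{lem:hardy}
For every ball $B_r$ with $r\le1$ we have $r^4\fint_{B_r}A_r\le C\D(r)$. In particular $\|A\|_1\le C$.
\end{lemma}

\begin{proof}
Let $\eta$ be a standard cutoff equal to $1$ on the concentric ball $B_{2r}$ and supported in $B_{3r}$. Put $w=\eta\,(u-\fint_{B_{3r}}u)$. Poincar\'e's inequality and a covering give $\|\nabla w\|_{L^2(\R^n)}^2\le Cr^{n-4}\D(r)$. The function $S=\partial_iw_j\partial_jw_i-(\dv w)^2$ is a combination of minors, so
\[
\int_{\R^n}\sup_{t>0}|e^{t\Delta}S|\le Cr^{n-4}\D(r).
\]
The remainder $S'=-\Delta P-S$ vanishes on $B_{2r}$, and the integral of $|S'|$ over any ball of radius $r$ is at most $Cr^{n-4}\D(r)$. For $|y|\ge r$ and $t\le r^2$ we have $K_t(y)\le Cr^{-n}e^{-|y|^2/8r^2}$. Hence $|e^{t\Delta}S'|\le Cr^{-4}\D(r)$ on $B_r$ for all such $t$.
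\end{proof}

\section{Structure estimates}\label{sec:structure}

The potential that controls the solution is
\[
W(x)=1+\int_0^1e^{s\Delta}Q_+(x)\,ds.
\]
It satisfies $\Delta W=e^\Delta Q_+-Q_+$, so that
\begin{equation}\label{eq:W}
\|W\|_{W^{2,m}}\le C(1+\|Q_+\|_m),\qquad 1<m<\infty.
\end{equation}
Since $e^{s\Delta}Q_+\le C$ for $s\ge1$, we also have $\int_0^2e^{s\Delta}Q_+\,ds\le CW$. The first proposition needs nothing beyond \eqref{eq:class}.

\begin{proposition}[Pointwise control by $W$]\label{prop:point}
For every weak solution,
\begin{gather}
t\,e^{t\Delta}(|u|^2+|P|)\le CW,\qquad 0<t\le1,\label{eq:morrey}\\
|e^{\tau\Delta}P|^2\le CW(A+W)\quad\text{a.e.},\qquad 0\le\tau\le1.\label{eq:hedberg}
\end{gather}
Moreover, for $1<a<2$ and $\phi\in H^1\cap L^\infty$,
\begin{equation}\label{eq:form}
\int|u|^aW^{-a/2}\phi^2\le C\|\phi\|_{H^1}^2 .
\end{equation}
\end{proposition}

\begin{proof}
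The last term of \eqref{eq:structure} is nonnegative. Thus for $0<t<t'\le1$,
\begin{equation}\label{eq:mono}
\Theta(x,t)+\int_t^{t'}e^{s\Delta}Q_-(x)\,ds\le\Theta(x,t')+\int_t^{t'}e^{s\Delta}Q_+(x)\,ds.
\end{equation}
As $|\Theta(x,1)|\le C$, this gives $\Theta\le CW$. From $|u|^2\le2Q_+-2P$ and $|P|\le2Q_+-P$ we obtain
\begin{equation}\label{eq:Theta}
t\,e^{t\Delta}(|u|^2+|P|)\le3\Theta(\cdot,t)+4t\,e^{t\Delta}Q_+.
\end{equation}
By \eqref{eq:kernel}, $t\,e^{t\Delta}Q_+\le C\int_t^{2t}e^{s\Delta}Q_+\,ds\le CW$. This proves \eqref{eq:morrey}.

Next, for every $t\in(0,1]$,
\[
|e^{\tau\Delta}P|\le tA+CW/t .
\]
For $t\ge\tau$ this follows from \eqref{eq:split} and \eqref{eq:morrey}, and for $t<\tau$ from \eqref{eq:morrey} alone. The choice $t=(W/(A+W))^{1/2}$ gives \eqref{eq:hedberg}.

For \eqref{eq:form}, set $Z=\int_0^\infty e^{-t}e^{t\Delta}(1+|u|^a)\,dt$. By Jensen's inequality, $e^{t\Delta}|u|^a\le(CW/t)^{a/2}$ for $t\le1$, while $e^{t\Delta}|u|^a\le C$ for $t\ge1$. Since $a<2$, it follows that $1\le Z\le CW^{a/2}$. The smooth function $Z^\varepsilon=e^{\varepsilon\Delta}Z$ solves $-\Delta Z^\varepsilon+Z^\varepsilon=1+e^{\varepsilon\Delta}|u|^a$. The classical test with $\phi^2/Z^\varepsilon$ yields
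\[
\int\frac{e^{\varepsilon\Delta}|u|^a}{Z^\varepsilon}\phi^2\le\int\Bigl(\phi^2+2\phi\nabla\phi\cdot\frac{\nabla Z^\varepsilon}{Z^\varepsilon}-\phi^2\frac{|\nabla Z^\varepsilon|^2}{(Z^\varepsilon)^2}\Bigr)\le\int(\phi^2+|\nabla\phi|^2).
\]
Let $\varepsilon\to0$ and apply Fatou's lemma.
\end{proof}

We now isolate what is needed from \eqref{eq:formal}. For $k\ge0$ and $\lambda>0$ let $T(s)=\min\{(s-k)_+,\lambda\}$. We say that a weak solution satisfies the \emph{Bernoulli inequality} if, for all such $k,\lambda$ and all $p>2$,
\begin{equation}\label{eq:bernoulli}
\phi:=T(Q)^{p/2}\in H^1\qquad\text{and}\qquad\frac{4(p-1)}{p^2}\int|\nabla\phi|^2\le\int|f||u|\,T(Q)^{p-1}.
\end{equation}

\begin{proposition}[Finite iteration]\label{prop:iteration}
If a weak solution satisfies the Bernoulli inequality, then $\|Q_+\|_m\le C$ for some $m=m(n,q)>n/2$.
\end{proposition}

\begin{proof}
We first show that, for $\ell,m\in(1,\infty)$,
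\begin{equation}\label{eq:step}
\frac1q-\frac1n+\frac1{2\ell}<\frac1m<\frac12-\frac1n\quad\Longrightarrow\quad\|Q_+\|_m\le C\|W\|_\ell^{1/2}.
\end{equation}
Put $p=m(n-2)/n$, so that $p>2$. By \eqref{eq:energyclass} there is $k\le C$ with $|\{Q>k\}|\le\frac12$. Then $\phi$ vanishes on at least half of the torus, and $\|\phi\|_{H^1}+\|\phi\|_{2^*}\le C\|\nabla\phi\|_2$. Choose $a<2$ so close to $2$ that
\[
b:=2-\frac2p-\frac2a>0,\qquad \frac1q+\frac1a+\frac1{2\ell}+\frac b{2^*}\le1.
\]
This is possible because, at $a=2$, the last sum equals $1+\frac1q-\frac1n+\frac1{2\ell}-\frac1m<1$. Now write
\[
|f||u|\,T(Q)^{p-1}=|f|\cdot\bigl(|u|W^{-1/2}\phi^{2/a}\bigr)\cdot W^{1/2}\cdot\phi^b .
\]
By \eqref{eq:bernoulli}, H\"older's inequality and \eqref{eq:form},
\[
\|\nabla\phi\|_2^2\le C\|f\|_q\|\phi\|_{H^1}^{2/a}\|W\|_\ell^{1/2}\|\phi\|_{2^*}^b\le C\|W\|_\ell^{1/2}\|\nabla\phi\|_2^{2-2/p}.
\]
The left side is finite. Hence $\|T(Q)\|_m=\|\phi\|_{2^*}^{2/p}\le C\|W\|_\ell^{1/2}$, uniformly in $\lambda$. Letting $\lambda\to\infty$ and using $W\ge1$, we obtain \eqref{eq:step}.

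By \eqref{eq:energyclass}, \eqref{eq:W} and Sobolev embedding, $\|W\|_{\ell_0}\le C$ with $1/\ell_0=1-4/n$. Suppose that $\|W\|_{\ell_j}\le C$ with $\ell_0\le\ell_j<\infty$. Since $q>n/2$, we can choose a finite $m_j\ne n/2$ with
\[
\frac1q-\frac1n+\frac1{2\ell_j}<\frac1{m_j}<\frac1n+\frac1{2\ell_j}\le\frac12-\frac1n .
\]
Then $\|Q_+\|_{m_j}\le C$ by \eqref{eq:step}. If $m_j>n/2$ we are done. Otherwise \eqref{eq:W} gives $\|W\|_{\ell_{j+1}}\le C$, where
\[
0<\frac1{\ell_{j+1}}=\frac1{m_j}-\frac2n<\frac1{2\ell_j}-\frac1n.
\]
The positive numbers $1/\ell_j$ drop by at least $1/n$ at each step, so the process stops.
\end{proof}

The last step is the regularity principle of \cite{FR94,FR94b,Struwe95}. We need it for weak solutions with no energy inequality, and so we include a proof.

\begin{proposition}\label{prop:regular}
If a weak solution has $\|Q_+\|_m\le N$ for some finite $m>n/2$, then it is regular, with a bound depending only on $n,q,M,m,N$.
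\end{proposition}

\begin{proof}
Constants may now depend on $m$ and $N$. With $\delta=1-n/(2m)>0$ we have $e^{s\Delta}Q_+\le Cs^{\delta-1}$ for $s\le1$, and hence $W\le C$. By \eqref{eq:morrey} and \eqref{eq:kernel},
\begin{equation}\label{eq:M2}
r^2\fint_{B_{2r}}(|u|^2+|Q|)\le C,\qquad r\le1.
\end{equation}

\emph{Step 1: scale-invariant bounds.} By \eqref{eq:split} and \eqref{eq:morrey}, $|P|\le tA_r+C/t$ for $t\le r^2$. Taking $t=(A_r+r^{-4})^{-1/2}$ gives $P^2\le C(A_r+r^{-4})$. Also $|Q|+|u|^2\le3(Q_++|P|)$ and $r^4\fint_{B_{2r}}Q_+^2\le C$. Lemma~\ref{lem:hardy} and a covering yield
\begin{equation}\label{eq:M4}
r^4\fint_{B_{2r}}(Q^2+|u|^4)\le C(1+\D(r)).
\end{equation}
In particular $u\in L^4$, so \eqref{eq:flux} holds on the whole torus with $g=\M(|u|^2)$. Passing to the limit in \eqref{eq:H}, we see that \eqref{eq:formal} holds in distributions. Test it with a standard cutoff between $B_r$ and $B_{2r}$. By \eqref{eq:M2}, $r^4\fint_{B_{2r}}|f||u|\le Cr^{3-n/q}\le Cr$, and therefore
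\begin{equation}\label{eq:vort}
r^4\fint_{B_r}|\omega|^2\le C\fint_{B_{2r}}\bigl(r^2|Q|+r^3|Q||u|\bigr)+Cr.
\end{equation}
Since $|\nabla u|^2=|\omega|^2+\partial_i\partial_j(u_iu_j)$, the same estimate holds for $|\nabla u|^2$ with the extra term $Cr^2\fint_{B_{2r}}|u|^2$. Using Cauchy--Schwarz, \eqref{eq:M2} and \eqref{eq:M4}, we get $\D(r)\le C+C(1+\D(r))^{1/2}$. As $\D(r)$ is finite, $\D(r)\le C$ for all $r\le1$.

\emph{Step 2: smallness.} Fix $x$; all balls in this step are centred at $x$. Since $|\Theta|\le C$, inequality \eqref{eq:mono} gives $\int_0^1e^{s\Delta}|Q|(x)\,ds\le C$. By \eqref{eq:kernel},
\[
\sum_{j\ge1}r_j^2\fint_{B_{2r_j}}|Q|\le C,\qquad r_j=2^{-j}.
\]
Given an integer $J\ge2^n$, there is thus an $r=r_j$, with $J\le j\le2J$, such that $r^2\fint_{B_{2r}}|Q|\le C/J$. From $\fint|Q||u|\le(\fint|Q|)^{1/2}(\fint|Q||u|^2)^{1/2}$, \eqref{eq:M4} and \eqref{eq:vort} we obtain
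\[
r^4\fint_{B_r}|\omega|^2\le CJ^{-1/2}.
\]
Let $w\in H^1_0(B_r)$ solve $\Delta w_i=\partial_j\omega_{ij}=\Delta u_i$. Then $r^2\fint_{B_r}|w|^2\le CJ^{-1/2}$. The difference $u-w$ is harmonic, so $|u-w|\le C/r$ on $B_{r/2}$ by \eqref{eq:M2}.

Put $\kappa=J^{-1/n}$ and $t'=\kappa r^2$. We estimate $\Theta(x,t')\le t'e^{t'\Delta}(|u|^2+|Q|)(x)$ by splitting the convolution. The ball $B_{r/2}$ contributes at most $C\kappa+C\kappa^{1-n/2}J^{-1/2}\le C\kappa$. For $|y|\ge r/2$ we have $K_{t'}(y)\le Ce^{-1/(32\kappa)}K_{2t'}(y)$, so by \eqref{eq:morrey} the complement also contributes at most $C\kappa$. Now \eqref{eq:mono} and \eqref{eq:Theta} give
\[
t\,e^{t\Delta}|u|^2(x)\le C(J^{-1/n}+4^{-J\delta})\qquad\text{for }t\le J^{-1/n}16^{-J}.
\]
This is uniform in $x$. Hence for each $\varepsilon>0$ there is $t_\varepsilon>0$, depending only on $\varepsilon,n,q,M,m,N$, such that
\begin{equation}\label{eq:small}
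\|e^{t\Delta}u\|_\infty\le\varepsilon t^{-1/2},\qquad 0<t\le t_\varepsilon.
\end{equation}

\emph{Step 3: second derivatives.} Since $u\in L^4$, the function $Y=\Delta u=\mathbb P((u\cdot\nabla)u)-f$ lies in $L^{4/3}$. From $u=e^{t\Delta}u-\int_0^te^{s\Delta}Y\,ds$ and \eqref{eq:small} we get, almost everywhere and for $t\le t_\varepsilon$,
\[
|u|\le t\,\M Y+\varepsilon t^{-1/2},\qquad|\nabla u|\le C_n\bigl(t^{1/2}\M Y+\varepsilon t^{-1}\bigr),
\]
where $C_n$ depends only on $n$. The choice $t=\min\{t_\varepsilon,(\varepsilon/\M Y)^{2/3}\}$ gives
\[
|u||\nabla u|\le4C_n\bigl(\varepsilon\M Y+\varepsilon^2t_\varepsilon^{-3/2}\bigr).
\]
So we can write $(u\cdot\nabla)u=\mathbf a\,\M Y+\mathbf g$ with measurable vector fields satisfying $|\mathbf a|\le4C_n\varepsilon$ and $|\mathbf g|\le4C_n\varepsilon^2t_\varepsilon^{-3/2}$. Thus $Y$ is a fixed point of
\[
X\longmapsto\mathbb P(\mathbf a\,\M X+\mathbf g)-f.
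\]
Since $|\M X_1-\M X_2|\le\M(X_1-X_2)$, for small $\varepsilon=\varepsilon(n,q)$ this map has Lipschitz constant at most $\frac12$ on both $L^{4/3}$ and $L^q$. Its fixed point in $L^q\subset L^{4/3}$ must be $Y$, and $\|Y\|_q\le C$. Hence $u\in W^{2,q}\subset L^\infty$, and \eqref{eq:ns} gives $\|\nabla P\|_q\le C$.
\end{proof}

\section{\texorpdfstring{One-sided $L^2$ pressure criteria}{One-sided L2 pressure criteria}}\label{sec:criteria}

It remains to derive the Bernoulli inequality from each one-sided condition. Fix $k,\lambda,p$ as in \eqref{eq:bernoulli} and put $\gamma=T^{p-1}$. This function is bounded, Lipschitz and nonnegative, and
\begin{equation}\label{eq:chain}
\gamma'(H)|\nabla H|^2=\frac{4(p-1)}{p^2}\bigl|\nabla T(H)^{p/2}\bigr|^2.
\end{equation}
In this section constants may also depend on $\lambda$, $p$ and the $L^2$ norm in the hypothesis. None of them survives in \eqref{eq:bernoulli}.

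\begin{proposition}\label{prop:Q}
A weak solution with $Q_+\in L^2$ satisfies the Bernoulli inequality.
\end{proposition}

\begin{proof}
Put $h=1+\M Q_+\in L^2$ and $G=A+h^2\in L^1$. Then $1\le W\le h\le G^{1/2}$. By \eqref{eq:hedberg},
\begin{equation}\label{eq:U}
|v|^2\le e^{\tau\Delta}|u|^2\le2h+2|e^{\tau\Delta}P|\le C(WG)^{1/2},
\end{equation}
uniformly in $\tau$. Next, $W\in H^2$ and $|\Delta W|\le h$. For $0<t\le1$, \eqref{eq:kernel} gives
\[
|\nabla W|\le C\int_0^1s^{-1/2}e^{2s\Delta}Q_+\,ds\le Ct^{1/2}h+Ct^{-1/2}W.
\]
With $t=W/h$ this becomes $|\nabla W|^2\le CWh$.

For $\Lambda\ge1$ we use the cutoff $\chi=\theta(W/\Lambda)$. Almost everywhere, it and its derivatives vanish where $W>2\Lambda$, and
\begin{equation}\label{eq:chi}
|\nabla\chi|^2+|\Delta\chi|\le Ch/\Lambda .
\end{equation}
Let $\Gamma(s)=\int_0^s\gamma$, so that $0\le\Gamma(H)\le Ch$. Testing \eqref{eq:H} with $\chi\gamma(H)$ and dropping the vorticity term, we obtain
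\[
\int\chi\gamma'(H)|\nabla H|^2\le\int\Gamma(H)(\Delta\chi+v\cdot\nabla\chi)+\int\chi\gamma(H)(F\cdot v+\dv\sigma-v\cdot\sigma).
\]
By \eqref{eq:U} and \eqref{eq:chi}, the first integral on the right is at most
\[
C\int h\Bigl(\frac h\Lambda+(\Lambda G)^{1/4}\Bigl(\frac h\Lambda\Bigr)^{1/2}\Bigr)\le C\Lambda^{-1/4}\int G .
\]
On $\{W\le2\Lambda\}$, \eqref{eq:U} bounds $e^{\tau\Delta}|u|^2$ by a fixed function in $L^2$. Lemma~\ref{lem:comm} therefore removes both terms containing $\sigma$, and
\[
\limsup_{\tau\to0}\int\chi\gamma'(H)|\nabla H|^2\le\int|f||u|\gamma(Q)+C\Lambda^{-1/4}.
\]
Now $T$ is bounded, $\chi^2\le\chi$, and $\|\nabla\chi\|_2\le C\Lambda^{-1/2}$. By \eqref{eq:chain} and weak lower semicontinuity, $\chi\phi\in H^1$ and
\[
\frac{2\sqrt{p-1}}p\|\nabla(\chi\phi)\|_2\le\Bigl(\int|f||u|\gamma(Q)+C\Lambda^{-1/4}\Bigr)^{1/2}+C\Lambda^{-1/2}.
\]
Since $W$ is finite almost everywhere, $\chi\phi\to\phi$ in $L^2$ as $\Lambda\to\infty$. This gives \eqref{eq:bernoulli}.
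\end{proof}

Under the second condition, the commutator is controlled only where $H$ is bounded above. This is not where $\gamma(H)$ is supported. The energy identity lets us pass from one region to the other.

\begin{proposition}\label{prop:P}
A weak solution with $P_-\in L^2$ satisfies the Bernoulli inequality.
\end{proposition}

\begin{proof}
Put $g=\M(P_-)\in L^2$. Then
\begin{equation}\label{eq:below}
\tfrac12|v|^2\le\tfrac12e^{\tau\Delta}|u|^2=H-e^{\tau\Delta}P\le H+g.
\end{equation}
Hence \eqref{eq:flux} holds with $E_\tau=\{H\le K\}$, for every fixed $K$. Let $\beta$ be a bounded Lipschitz function that vanishes on some half-line $[K,\infty)$. When \eqref{eq:H} is tested with $\beta(H)$, the drift term integrates to zero, and we get
\begin{equation}\label{eq:renorm}
\lim_{\tau\to0}\int\beta'(H)|\nabla H|^2=\int\beta(Q)\bigl(f\cdot u-|\omega|^2\bigr).
\end{equation}

We claim that
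\begin{equation}\label{eq:energy}
\int|\omega|^2=\int|\nabla u|^2=\int f\cdot u .
\end{equation}
The first equality holds for all divergence-free fields in $H^1$. For the second, take $L\ge1$ and set
\[
\beta_L(s)=\min\{1,(2-s/L)_+\},\qquad\Psi_L(s)=\int_s^\infty\beta_L,\qquad\eta=\theta\Bigl(\frac{|v|^2}{4L}\Bigr).
\]
Then $0\le\Psi_L(s)\le(2L-s)_+$. By \eqref{eq:renorm} with $\beta=\beta_L$,
\begin{equation}\label{eq:level}
\limsup_{\tau\to0}\frac1L\int_{\{L<H<2L\}}|\nabla H|^2\le C,
\end{equation}
with $C$ independent of $L$. Test \eqref{eq:lamb} with $\eta\beta_L(H)v$. Using $v\cdot\Omega v=0$ and $\beta_L(H)\nabla H=-\nabla\Psi_L(H)$, we find
\begin{equation}\label{eq:two}
\begin{aligned}
\int\eta\beta_L(H)\bigl(F\cdot v-|\nabla v|^2\bigr)={}&\int\beta_L(H)(v\cdot\partial_jv)\partial_j\eta+\int\Psi_L(H)\,v\cdot\nabla\eta\\
&+\int\eta\beta_L'(H)(v\cdot\partial_jv)\partial_jH+\int\eta\beta_L(H)\,v\cdot\sigma .
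\end{aligned}
\end{equation}
Let $\Sigma=\{|v|^2\ge4L\}\cup\{H\ge L\}$. Its measure is at most $C/L$. Since the functions $|\nabla v|^2$ are uniformly integrable,
\[
\varepsilon_L:=\sup_{0<\tau\le1}\|\nabla v\|_{L^2(\Sigma)}\longrightarrow0\qquad\text{as }L\to\infty.
\]
We bound the four terms on the right of \eqref{eq:two} in turn. Since $|v||\nabla\eta|\le C|\nabla v|\mathbf 1_\Sigma$, the first is at most $C\varepsilon_L^2$ in absolute value. Where $\nabla\eta\ne0$ we have $|v|^2\ge4L$, so \eqref{eq:below} gives $H\ge2L-g$ and $\Psi_L(H)\le g$. The second term is thus at most $C\|g\|_2\varepsilon_L$. On the support of $\eta$ we have $|v|^2\le8L$. By \eqref{eq:level}, the upper limit of the third term as $\tau\to0$ is therefore at most $C\varepsilon_L$. The fourth tends to zero because $\sigma\to0$ in $L^1$. Letting $\tau\to0$ and then $L\to\infty$ in \eqref{eq:two} proves \eqref{eq:energy}.

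Finally, apply \eqref{eq:renorm} with $\beta=\gamma-\lambda^{p-1}$. The constant contributes nothing, by \eqref{eq:energy}. Thus
\[
\lim_{\tau\to0}\int\gamma'(H)|\nabla H|^2=\int\gamma(Q)\bigl(f\cdot u-|\omega|^2\bigr)\le\int|f||u|\gamma(Q).
\]
Now \eqref{eq:chain} and weak lower semicontinuity give \eqref{eq:bernoulli}.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A regular solution has $u\in L^\infty$ and $P\in L^2$, so (iii) implies (i) and (ii). Conversely, assume (i) or (ii). Proposition~\ref{prop:P} or Proposition~\ref{prop:Q} gives the Bernoulli inequality. Propositions~\ref{prop:iteration} and~\ref{prop:regular} then show that the solution is regular, with a bound depending only on $n$, $q$ and $M$. A regular solution satisfies $\|\nabla u\|_2^2=\int f\cdot u$. So we may take $M=C(n,q)\|f\|_q$, which proves the stated estimate.
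\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
We show that $P\in L^2$; constants may depend on the quantity in \eqref{eq:one}. Mixed norms are taken first in $x_h$ and then in $z$. As in \cite{LiuLuo}, the last component of \eqref{eq:ns} can be written
\begin{equation}\label{eq:directional}
\partial_z(P-E)=\Delta_hu_5-\dv_h(u_5u_h)+f_5,\qquad E=\partial_zu_5-u_5^2.
\end{equation}
Sobolev's inequality on $\T^4$ gives $u\in L^2_zL^4_h$. The trace theorem and the embedding $H^{1/2}(\T^4)\subset L^{8/3}(\T^4)$ give $u\in L^\infty_zL^{8/3}_h$. Hence
\[
\int u_5^4\le\int_\T\|u_5\|_{L^\infty_h}^{4/3}\|u_5\|_{L^{8/3}_h}^{8/3}\,dz<\infty,
\]
and so $E\in L^2$.

Let a bar denote the average in $z$, and put $V=P-E$. Averaging the pressure equation gives $-\Delta_h\overline P=\sum_{i,j\le4}\partial_i\partial_j\overline{u_iu_j}$. Since $\overline{|u|^2}\in L^2(\T^4)$, it follows that $\overline V=\overline P+\overline{u_5^2}\in L^2(\T^4)$. For $0<t\le1$,
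\[
|e^{t\Delta}V(x_h,z)|\le|e^{t\Delta_h}\overline V(x_h)|+\int_\T|e^{t\Delta}\partial_zV(x_h,y)|\,dy.
\]
Insert \eqref{eq:directional} and use the four-dimensional estimate
\[
\|\nabla_h^je^{t\Delta_h}g\|_{L^\infty_h}\le Ct^{-j/2-2/s}\|g\|_{L^s_h}
\]
with $(j,s)=(0,2)$, $(2,\infty)$ and $(1,4)$. Each of these choices gives the power $t^{-1}$, so
\[
\|e^{t\Delta}V\|_\infty\le\frac Ct\Bigl(\|\overline V\|_{L^2_h}+\|f_5\|_{L^1_zL^2_h}+\|u_5\|_{L^1_zL^\infty_h}+\|u_5\|_{L^2_zL^\infty_h}\|u_h\|_{L^2_zL^4_h}\Bigr)\le\frac Ct.
\]
By \eqref{eq:split}, $|P|\le tA+C/t+\M E$. With $t=(1+A)^{-1/2}$ we obtain
\[
|P|\le C(1+A)^{1/2}+\M E\in L^2,
\]
and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
We use Struwe's partial regularity theorem~\cite{Struwe88}: an $H^1$ solution in a five-dimensional domain, with bounded force and satisfying \eqref{eq:lei}, is H\"older continuous outside a relatively closed set $\mathcal S$ of one-dimensional Hausdorff measure zero.

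Fix $x_0\in\mathcal O$ and $q\in(5/2,\infty)$. Almost every small sphere about $x_0$ misses $\mathcal S$. So there are radii $R_1<R_2<\frac12$ such that $\overline{B_{R_2}}\subset\mathcal O$ and the closure of the shell $\mathcal R=B_{R_2}\setminus\overline{B_{R_1}}$ misses $\mathcal S$. By interior Stokes estimates, $u\in W^{2,q}$ and $P\in W^{1,q}$ near $\overline{\mathcal R}$.

Choose $\eta\in C_c^\infty(B_{R_2})$ with $0\le\eta\le1$ and $\eta=1$ near $\overline{B_{R_1}}$. The function $u\cdot\nabla\eta$ has compact support in $\mathcal R$ and mean zero. Bogovskii's operator~\cite[Chapter III]{Galdi} gives $w\in W^{2,q}_0(\mathcal R)$ with $\dv w=u\cdot\nabla\eta$. Extend $\tilde u=\eta u-w$ and $\tilde P=\eta P$ periodically. In a unit cell, $\tilde u$ is divergence free and compactly supported, so it has mean zero. After $\tilde P$ is normalized, this pair is a weak solution on $\T^5$. Its force equals $f$ in $B_{R_1}$, belongs to $L^q$ near $\overline{\mathcal R}$, and vanishes in the rest of the cell.

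Since $\tilde u$ is bounded and $\tilde P$ is square integrable in $\mathcal R$, the pair satisfies (i), (ii) or \eqref{eq:one}, according to the hypothesis. Theorem~\ref{thm:main} or Theorem~\ref{thm:one} now gives $u\in W^{2,q}(B_{R_1})$.
\end{proof}

\begin{remark}
The proof shows that a weak solution on $\T^n$ is regular if and only if it satisfies the Bernoulli inequality. The $L^2$ hypotheses serve only to justify that inequality. This is why the final bound does not depend on $\|P_-\|_2$ or $\|Q_+\|_2$.
\end{remark}

\begin{remark}\label{rem:endpoint}
The class \eqref{eq:class} gives $P_-,Q_+\in L^{n/(n-2)}$, and the range between $n/(n-2)$ and $2$ remains open. The following count is only heuristic, but it suggests that passing below $2$ requires another idea. Suppose that the velocity has size $d^{-(c-1)/3}$ at distance $d$ from a set of codimension $c$, where $4<c\le n$. The Dirichlet integral is then finite, while the energy flux through the surfaces of constant $d$ has a size independent of $d$. The corresponding pressure lies in $L^m$ for $m<3c/(2c-2)$, and this threshold increases to $2$ as $c$ decreases to $4$. We do not know whether such solutions exist.
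\end{remark}

\end{document}
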